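\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cat}{\mathrm G}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathbf e}
\setlist[enumerate]{label=\textnormal{(\roman*)},itemsep=3pt}

\title[Novikov--Shubin invariants of the Heisenberg group]
{Complex Actions and Novikov--Shubin Invariants of the Heisenberg Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

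\begin{document}

\begin{abstract}
We disprove the Lott--L\"uck conjecture on Novikov--Shubin invariants for every group of polynomial growth that is not virtually abelian. The standard Cayley graph of the discrete Heisenberg group is already a counterexample: its spectral measure gives $[-\varepsilon,\varepsilon]$ a mass asymptotic to $8\Cat^2/(21\zeta(3)\log^2\varepsilon)$, where $\Cat$ is Catalan's constant. The coefficient is a weighted sum of squared complex actions, one for each rational flux with even denominator.

We also construct an integral matrix over this group with a positive irrational invariant. A virtually polycyclic group has only positive invariants exactly when it is virtually abelian. The same condition characterizes the finitely generated amenable groups whose cogrowth series is D-finite for every finite symmetric generating set.
\end{abstract}

\maketitle
\tableofcontents

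\section{Introduction}

Novikov--Shubin invariants measure how much spectrum an invariant operator has near zero. Over an abelian group, Fourier analysis turns this into a question about sublevel sets of a real-analytic function, and the answer is a power law. Over the Heisenberg group there are also exponentially small spectral values, whose size is set by complex trajectories. We compute their total mass and show that it dominates every power.

\subsection{Spectral question and discrete Heisenberg model}

Let $\Gamma$ be a group and let $T$ be a matrix over $\C\Gamma$, acting through the regular representation. Its spectral density function and Novikov--Shubin invariant are
\[
F_T(\varepsilon)=\tr_\Gamma \mathbf 1_{[0,\varepsilon]}(|T|),\qquad
\alpha(T)=\liminf_{\varepsilon\to0^+}
\frac{\log\bigl(F_T(\varepsilon)-F_T(0)\bigr)}{\log\varepsilon}.
\]
If $F_T$ is constant near zero, one writes $\alpha(T)=\infty^+$, and we count this value as positive. The function $F_T$ is unchanged when $\Gamma$ is replaced by a larger group. See \cite[Chapter~2]{LuckBook} for background.

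Lott and L\"uck \cite{LL} conjectured that the Novikov--Shubin invariants of the universal cover of a compact manifold are positive rational numbers or $\infty^+$. For a given finitely presented fundamental group $\Gamma$, this is a statement about all matrices over $\Z\Gamma$. It holds for virtually abelian groups \cite{Lott,LuckZd} and virtually free groups \cite{Sauer}. It fails in general. Grabowski \cite{Grabowski} obtained vanishing invariants from wreath products, and Kotowski--Vir\'ag \cite{KV} obtained them for lamplighter groups and lattices in $\mathrm{Sol}$, from the singularity of Dyson's disordered chain \cite{Dyson}. These groups have exponential growth, and the constructions use the independence or mixing of the associated dynamical systems. As far as we know, the conjecture had not been decided for any group of polynomial growth that is not virtually abelian.

Every such group contains the discrete Heisenberg group
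\[
H=\langle x,y\mid [x,[x,y]]=[y,[x,y]]=1\rangle .
\]
Our main object is its adjacency operator
\[
h=x+x^{-1}+y+y^{-1}.
\]
The spectral measure of $h$ is the density of states of Harper's operator averaged over the magnetic flux. Its behavior at the edges $\pm4$ was studied in \cite{BVZ,KS}. The relevant dynamical systems are circle rotations, so no mixing is available.

A related picture appears in Tang's analysis \cite{Tang} of the heat kernel on the continuous Heisenberg group. There a Fourier transform along the center produces a phase in one variable. Its critical values are actions of complex geodesics, and their differences locate the singularities of a density pushed forward to the action variable. We use the same transform on the lattice, where an analogous phase appears; the Borel continuation theorems of \cite{Tang} are not needed. Near a rational flux with denominator $2r$, the phase and the difference of its critical values are
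\begin{equation}\label{eq:phase}
\Phi_r(u)=\frac1{2r}\int_0^u\log|\tan\pi rv|\dd v,\qquad
A_r=\frac{\Cat}{\pi r^2},
\end{equation}
where $\Cat=\sum_{k\ge0}(-1)^k(2k+1)^{-2}$. A flux at a small distance $|\delta|$ from this rational carries states of density about $2r|\delta|$ at energies of size about $e^{-A_r/|\delta|}$. To leading order, the spectral measure of $h$ near zero is the sum of the pushforwards of these densities.

Three other ingredients have earlier sources. Helffer--Sj\"ostrand \cite{HS} developed the semiclassical analysis of Harper's operator near a fixed rational flux. The off-diagonal form of that operator is the chiral gauge; see \cite{JK}. Counting small eigenvalues through the oscillations of an alternating sum of logarithms is the method of \cite{KV}. The main analytic task here is to control all fluxes at once, without losing even a factor $\log\log(1/\varepsilon)$.

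The results also bear on the cogrowth series, which counts closed walks in a Cayley graph. Kontsevich asked whether this series is always D-finite for linear groups, that is, whether it solves a linear differential equation with polynomial coefficients. Garrabrant--Pak \cite{GP} showed that it need not be, and Bell--Mishna \cite{BM} showed that it never is for amenable groups of superpolynomial growth. For polynomial growth, Pak--Soukup \cite{PS} proved an uncomputability result, and Bodart \cite{Bodart} found a non-D-finite example for a generating multiset of $H\rtimes\Z/2$. Bodart's closing remarks raise the problem of reaching every virtually nilpotent group that is not virtually abelian. We obtain this with ordinary generating sets.

\subsection{Main results}

The first result disproves the positivity assertion.

\begin{theoremA}[Logarithmic singularity at zero energy; Theorem~\ref{thm:spike}]
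As $\varepsilon\to0^+$,
\begin{equation}\label{eq:spike}
F_h(\varepsilon)\sim\frac{c_*}{\log^2\varepsilon},\qquad
c_*=\sum_{r\ge1}2r\,\varphi(2r)A_r^2=\frac{8\Cat^2}{21\,\zeta(3)},
\end{equation}
where $\varphi$ is Euler's function. In particular, $F_h(0)=0$ and $\alpha(h)=0$.
\end{theoremA}

Rationality fails as well, even among positive invariants.

\begin{theoremB}[Irrational invariants; Theorem~\ref{thm:power} and Corollary~\ref{cor:irrational}]
For every real $\kappa\ge2$ there is $B_\kappa\in\R H$ with $F_{B_\kappa}(\varepsilon)\asymp\varepsilon^{4/(4\kappa+5)}$. There is a $2\times2$ matrix $B$ over $\Z H$ with
\[
\alpha(B)=\frac4{21+4\sqrt2}.
\]
\end{theoremB}

Both examples pass to every group containing $H$, and they are realized by closed manifolds (Corollary~\ref{cor:manifolds}). Theorem~A leads to two classifications.

\begin{theoremC}[Characterizations of virtually abelian groups; Theorems~\ref{thm:polycyclic}, \ref{thm:cayley}, and \ref{thm:cogrowth}]
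Let $\Gamma$ be finitely generated.
\begin{enumerate}
\item If $\Gamma$ is virtually polycyclic, then all matrices over $\Z\Gamma$ have positive Novikov--Shubin invariant if and only if $\Gamma$ is virtually abelian.
\item If $\Gamma$ contains $H$, then it has a finite symmetric generating set whose adjacency operator has the asymptotics \eqref{eq:spike} and whose cogrowth series is not D-finite.
\item If $\Gamma$ is amenable, then its cogrowth series is D-finite for every finite symmetric generating set if and only if $\Gamma$ is virtually abelian.
\end{enumerate}
\end{theoremC}

\subsection{Organization}
Section~\ref{sec:fourier} reduces the problem to operators on $\Z$ and gives two counting lemmas. Section~\ref{sec:actions} computes the contribution of a single rational flux, and Section~\ref{sec:global} sums these contributions. Section~\ref{sec:irrational} constructs the irrational invariants. Section~\ref{sec:groups} treats larger groups and cogrowth.

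\section{Fourier reduction and local spectral mass}\label{sec:fourier}

Throughout, we write
\[
L=\log(1/\varepsilon),\qquad \e(u)=e^{2\pi iu},
\]
and $\|u\|$ denotes the distance from a real number $u$ to $\Z$. The letters $c,C$ denote positive constants that may change between lines.

\subsection{The fiber operators}

Let $\Gamma=\Lambda\rtimes\langle t\rangle$, with $\Lambda\cong\Z^m$ and $t$ of infinite order. Each character $\xi$ of $\Lambda$ defines a representation on $\ell^2(\Z)$ by
\[
\pi_\xi(t)\delta_n=\delta_{n+1},\qquad
\pi_\xi(a)\delta_n=\xi(t^{-n}at^n)\delta_n\quad(a\in\Lambda).
\]
For every $n$ and every $T\in\C\Gamma$ we have $\tr_\Gamma T=\int\langle\pi_\xi(T)\delta_n,\delta_n\rangle\dd\xi$, as one checks on group elements.

Given a bounded operator $T$ on $\ell^2(\Z)$ and a finite interval $I\subset\Z$, let $P_I$ be the coordinate projection and set
\[
\Pi=\mathbf 1_{[0,\varepsilon]}(|T|),\qquad
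m_I=\tr(P_I\Pi P_I)=\|P_I\Pi\|_{\HS}^2\le|I|.
\]
Compactly supported measures are determined by their moments. Hence, with $m_I$ computed for $\pi_\xi(T)$,
\begin{equation}\label{eq:trace}
F_T(\varepsilon)=\frac1{|I|}\int m_I\dd\xi\qquad(T\in\C\Gamma).
\end{equation}

For $H$, take $t=x$, $a=x^{-1}y$, and $z=a^{-1}x^{-1}ax$. Then $z$ generates the center, $\Lambda=\langle a,z\rangle$, and $x^{-n}ax^n=az^n$. Parametrize the characters by
\[
\xi(a)=-\e(u),\qquad \xi(z)=\e(\theta),\qquad u,\theta\in\R/\Z.
\]
We call $\theta$ the flux. A shift by one site replaces $u$ with $u+\theta$, so
\begin{equation}\label{eq:nu}
F_T(\varepsilon)=\int_0^1\nu_\theta(\varepsilon)\dd\theta,\qquad
\nu_\theta(\varepsilon):=\frac1{|I|}\int_0^1m_I\dd u,
\end{equation}
and $\nu_\theta$ does not depend on $I$. We may therefore choose $I$ in terms of $\theta$ and $\varepsilon$.

\begin{lemma}\label{lem:count}
Let $T$ be bounded on $\ell^2(\Z)$.
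\begin{enumerate}
\item If $\psi_1,\dots,\psi_p$ are orthonormal and supported in $I$, then
\[
m_I\ge p-\varepsilon^{-2}\sum_i\|T\psi_i\|^2.
\]
\item If $P_I=KT+R$ with $\operatorname{rank}R\le p$, then $m_I\le p+\varepsilon^2\|K\|_{\HS}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $m_I\ge\sum_i\|\Pi\psi_i\|^2$ and $\|(1-\Pi)\psi_i\|\le\|T\psi_i\|/\varepsilon$. For (ii), let $Q$ be the orthogonal projection onto the range of $R$. Then $\|QP_I\Pi\|_{\HS}^2\le p$, while $(1-Q)P_I\Pi=(1-Q)KT\Pi$ and $\|T\Pi\|\le\varepsilon$.
\end{proof}

\subsection{Jacobi matrices with zero diagonal}

For a bounded sequence $b_k>0$, define
\[
(J\psi)_k=b_{k-1}\psi_{k-1}+b_k\psi_{k+1},\qquad
V_0=0,\quad V_{k+1}-V_k=(-1)^k\log b_k.
\]
We call $V$ the potential of $J$. With $\sigma=(-1)^k$, the definition gives
\begin{equation}\label{eq:telescope}
e^{\sigma V_k}(J\psi)_k=e^{\sigma V_{k-1}}\psi_{k-1}+e^{\sigma V_{k+1}}\psi_{k+1}.
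\end{equation}

\begin{lemma}\label{lem:jacobi}
Let $D\ge0$.
\begin{enumerate}
\item Let $k_-<j<k_+$, where $k_\pm$ have the parity opposite to $j$, and assume that $(-1)^j(V_j-V_{k_\pm})\ge D$. There is a unit vector $\psi$, supported on the sites of $(k_-,k_+)$ with the parity of $j$, such that $\|J\psi\|\le\sqrt2e^{-D}$.
\item Let $Z\subset I$. Assume that for every $j\in I$ there is $j_0\in Z$ of the same parity such that $(-1)^j(V_j-V_k)\le D$ for all $k$ between $j$ and $j_0$. Then
\[
m_I\le|Z|+|I|^2e^{2(D-L)}.
\]
\item If $I$ is a union of $p$ intervals, on each of which $V$ has oscillation at most $D$, then $m_I\le2p+|I|^2e^{2(D-L)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On the indicated sites, set $\psi_i=(-1)^{\lfloor i/2\rfloor}\exp((-1)^jV_i)$. By \eqref{eq:telescope}, $J\psi$ is supported at $k_\pm$, where its modulus is $\exp((-1)^jV_{k_\pm})$. Now divide by $\|\psi\|\ge\exp((-1)^jV_j)$.

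(ii) An alternating sum of the identities \eqref{eq:telescope} gives
\[
\psi_j=\pm e^{(-1)^j(V_j-V_{j_0})}\psi_{j_0}
+\sum_k\pm e^{(-1)^j(V_j-V_k)}(J\psi)_k,
\]
where $k$ runs over the sites of the opposite parity between $j$ and $j_0$. This is a decomposition $P_I=R+KJ$ with $\operatorname{rank}R\le|Z|$. The matrix $K$ is supported on $I\times I$ and its entries have modulus at most $e^D$. Apply Lemma~\ref{lem:count}(ii).

(iii) Put the first two sites of each interval into $Z$, or its only site if it has just one.
\end{proof}

Since $h=x(1+a)+(1+a^{-1})x^{-1}$, a diagonal unitary conjugates $\pi_\xi(h)$ to the Jacobi matrix with $b_k=2|\sin\pi(u+k\theta)|$. This conjugation preserves $m_I$, and all $b_k$ are positive for almost every $u$. The potential is
\begin{equation}\label{eq:potential}
V_n=\sum_{0\le j<n}(-1)^jg(u+j\theta),\qquad
g(u)=\log|2\sin\pi u|=-\sum_{k\ge1}\frac{\cos2\pi ku}{k},
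\end{equation}
where the Fourier series converges in $L^2(\R/\Z)$. In Sections~\ref{sec:actions} and \ref{sec:global}, the quantities $m_I$ and $\nu_\theta$ refer to $h$.

\section{Resonant phases and complex actions}\label{sec:actions}

We identify the phase attached to a rational flux, and then compute the spectral mass at distance $O(1/L)$ from that flux.

\subsection{The action spectrum}

Let $\theta_0\in\Q/\Z$ have denominator $\ell$. The mean slope of the potential at this flux is
\[
\bar g(u)=\frac1{2\ell}\sum_{j=0}^{2\ell-1}(-1)^jg(u+j\theta_0).
\]

\begin{lemma}\label{lem:phase}
If $\ell$ is odd, then $\bar g=0$ almost everywhere. If $\ell=2r$, then $\bar g=\Phi_r'$ almost everywhere, with $\Phi_r$ as in \eqref{eq:phase}. The function $\Phi_r$ is continuous and has period $1/r$. Its critical points are $\frac1{4r}+\frac1{2r}\Z$, it is strictly monotone between consecutive ones, and its critical values are alternately $-A_r/2$ and $A_r/2$.
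\end{lemma}

\begin{proof}
For odd $\ell$, the terms $j$ and $j+\ell$ cancel. Let $\ell=2r$. The even multiples of $\theta_0$ run through $\frac1r\Z/\Z$, and the odd multiples run through its translate by $\frac1{2r}$. The identity $\sum_{i=0}^{r-1}g(u+i/r)=g(ru)$ gives
\[
2r\,\bar g(u)=g(ru)-g(ru+\tfrac12)=\log|\tan\pi ru|.
\]
The remaining claims follow from $\int_0^{\pi/4}\log\tan v\dd v=-\Cat$ and the symmetries of the tangent.
\end{proof}

These critical values have a classical meaning. At the flux $\theta_0$ with denominator $2r$, the operator $J$ is periodic, and the solutions of $J\psi=0$ on the two sublattices grow at the rates $\pm\Phi_r'(u)$. Thus the zero-energy Bloch momentum is real exactly at the critical points of $\Phi_r$, which are the Dirac points. Between two of them it is complex, and $A_r$ is the absolute value of the imaginary part of the action along this complex trajectory.

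\subsection{The spectral mass near a rational flux}

\begin{proposition}\label{prop:local}
Fix $s\ne0$ and set $\theta=\theta_0+s/L$. Then
\[
\lim_{L\to\infty}L\,\nu_\theta(e^{-L})=
\begin{cases}
2r|s|,&\ell=2r,\ |s|<A_r,\\
0,&\ell=2r,\ |s|>A_r,\\
0,&\ell\text{ odd}.
\end{cases}
\]
\end{proposition}

\begin{proof}
Fix $X>0$, take $I=\{0,\dots,\lfloor XL\rfloor\}$, and set
\[
W_u(\tau)=\int_0^\tau\bar g(u+sv)\dd v.
\]
We first claim that
\begin{equation}\label{eq:profile}
\int_0^1\sup_{0\le\tau\le X}
\bigl|L^{-1}V_{\lfloor\tau L\rfloor}-W_u(\tau)\bigr|\dd u\longrightarrow0.
\end{equation}
If $g$ is replaced by a continuous function, grouping the terms of \eqref{eq:potential} into blocks of length $2\ell$ gives uniformly convergent Riemann sums. Changing $g$ by a function of $L^1$ norm $\eta$ changes the left side of \eqref{eq:profile} by at most $2X\eta$. This proves the claim.

Next, split $I$ from left to right into maximal intervals on which $V$ has oscillation at most $L/2$. Each interval except the last uses up more than $L/2$ of the total variation. Lemma~\ref{lem:jacobi}(iii) gives, for large $L$,
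\[
m_I\le3+\frac4L\sum_{j\in I}|g(u+j\theta)|.
\]
Hence the functions $m_I$ are bounded in $L^2(\dd u)$, and so they are uniformly integrable.

By \eqref{eq:profile}, every sequence $L\to\infty$ has a subsequence along which the rescaled potential converges uniformly to $W_u$ for almost every $u$. Fix such a subsequence and such a $u$. By Lemma~\ref{lem:phase}, either $W_u=0$, or
\[
W_u(\tau)=\frac{\Phi_r(u+s\tau)-\Phi_r(u)}{s}.
\]
In the second and third cases of the proposition, $W_u$ has oscillation less than one. Lemma~\ref{lem:jacobi}(iii) with $p=1$ then gives $\limsup m_I\le2$.

In the first case, $W_u$ has $p$ turning points in $(0,X)$, with $\bigl|p-2r|s|X\bigr|\le1$. Consecutive turning values differ by $A_r/|s|>1$. For each turning point $\tau$, mark a site within distance one of $\tau L$, even at a maximum and odd at a minimum.

Let $Z$ consist of the marked sites and the two sites at each end of $I$. From an even site, move in a direction in which $W_u$ increases, up to the next maximum or the end of $I$. From an odd site, move in a direction in which it decreases. Uniform convergence shows that the hypothesis of Lemma~\ref{lem:jacobi}(ii) holds with $D=L/2$ for large $L$. Thus $\limsup m_I\le p+4$.

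For the lower bound, apply Lemma~\ref{lem:jacobi}(i) to each triple of consecutive marked sites, with $D=\lambda L$ for a fixed $\lambda\in(1,A_r/|s|)$. The resulting vectors have disjoint supports and satisfy $\|J\psi\|=o(\varepsilon)$. Lemma~\ref{lem:count}(i) gives $\liminf m_I\ge p-2$.

Uniform integrability allows us to integrate these bounds in $u$. By \eqref{eq:nu}, every limit point of $L\nu_\theta$ lies within $5/X$ of the asserted value. Let $X\to\infty$.
\end{proof}

\section{Global summation over the flux}\label{sec:global}

Proposition~\ref{prop:local} concerns one rational at a time. To sum its limits, we need a bound for every $\theta$ that improves as the relevant denominator grows.

\subsection{A uniform Diophantine bound}

Set $\beta=2\theta$, and let $\eta\in(0,1)$ be an absolute constant fixed below. Define $q=q(\theta,L)$ as the least positive integer with
\begin{equation}\label{eq:q}
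\|q\beta\|<\frac1{\eta L\sqrt q}.
\end{equation}
Dirichlet's theorem gives $q\le\lceil\eta^2L^2\rceil$. By minimality,
\begin{equation}\label{eq:minimal}
\|k\beta\|\ge\frac1{\eta L\sqrt k}>\|q\beta\|\qquad(1\le k<q).
\end{equation}

\begin{lemma}\label{lem:sums}
There are absolute constants $C_0,C$ such that
\begin{gather}
\sum_{1\le k<q}\frac1{k\|k\beta\|}\le C_0\eta L,\qquad
\sum_{1\le k<q}\frac{\|q\beta\|^2}{\|k\beta\|^2}\le C,\label{eq:low}\\
\sum_{lq\le k<(l+1)q}\min\Bigl(2q,\frac1{\|k\beta\|}\Bigr)\le Cq\log(2q)
\qquad(l\ge1).\label{eq:high}
\end{gather}
\end{lemma}

\begin{proof}
Consider a dyadic range $M\le k<2M$ with $k<q$. By \eqref{eq:minimal}, the points $k\beta$ are at distance at least $(\eta L\sqrt{2M})^{-1}$ from one another and from zero in $\R/\Z$. This range contributes at most $C\eta LM^{-1/2}\log(2M)$ to the first sum. Summing over powers of two proves the first bound.

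The points $0,\beta,\dots,(q-1)\beta$ are more than $\|q\beta\|$ apart. Hence the second sum is at most $2\zeta(2)$, and $\|q\beta\|\le1/q$.

Let $p$ be an integer nearest to $q\beta$. By \eqref{eq:minimal}, $p$ is coprime to $q$, and $|\beta-p/q|\le q^{-2}$. Any $q$ consecutive multiples of $\beta$ therefore lie within $1/q$ of distinct points of a translate of $\frac1q\Z/\Z$. Each arc of length $1/q$ contains a bounded number of them, which gives \eqref{eq:high}.
\end{proof}

We now fix $\eta$ so that $C_0\eta\le1/16$.

\begin{proposition}\label{prop:uniform}
For all sufficiently large $L$ and all $\theta$,
\[
\nu_\theta(e^{-L})\le\frac{C\log(2q)}{qL},\qquad q=q(\theta,L).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:potential},
\[
V_n=-\operatorname{Re}\sum_{k\ge1}\frac{\e(ku)}kD_n(k),\qquad
D_n(k)=\sum_{0\le j<n}(-\e(k\theta))^j.
\]
Since $|1+\e(k\theta)|\ge2\|k\beta\|$, summing the geometric series gives
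\[
|D_n(k)|\le\min\Bigl(n,\frac1{\|k\beta\|}\Bigr),\qquad
|D_{2q}(k)|\le\frac{\pi k\|q\beta\|}{\|k\beta\|}\quad(k<q).
\]
Parseval's identity and Lemma~\ref{lem:sums} now yield
\begin{equation}\label{eq:block}
\int_0^1V_{2q}^2\dd u\le
C+\sum_{l\ge1}\frac{2q\cdot Cq\log(2q)}{(lq)^2}\le C\log(2q).
\end{equation}

Take $I=\{0,\dots,2q\lceil L\rceil-1\}$, divided into $\lceil L\rceil$ blocks of length $2q$. Then $|I|\le CL^3$. Let $g^\sharp$ be the part of the Fourier series of $g$ with $k>L^{12}$. Its $L^2$ norm is $O(L^{-6})$, so the set
\[
\mathcal E=\Bigl\{u:\sum_{j\in I}|g^\sharp(u+j\theta)|>1\Bigr\}
\]
has measure at most $C|I|L^{-6}$. Consequently $\int_{\mathcal E}m_I\dd u\le C|I|^2L^{-6}\le C$.

Let $u\notin\mathcal E$. Use \eqref{eq:low} for the frequencies $k<q$ and \eqref{eq:high} for $q\le k\le L^{12}$. For $0\le i<\lceil L\rceil$ and $0\le n\le2q$, this gives
\[
|V_{2qi+n}-V_{2qi}|\le\frac L{16}+C\log^2L+1\le\frac L8.
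\]
Split the sequence $(V_{2qi})_i$ from left to right into maximal runs of oscillation at most $L/4$. The number of runs is at most
\[
1+\frac4L\sum_{0\le i<\lceil L\rceil}|V_{2q(i+1)}-V_{2qi}|.
\]
On the union of the blocks in one run, $V$ has oscillation at most $L/2$. Lemma~\ref{lem:jacobi}(iii) gives
\[
m_I\le3+\frac8L\sum_{0\le i<\lceil L\rceil}|V_{2q(i+1)}-V_{2qi}|.
\]
As a function of $u$, each increment is a translate of $V_{2q}$. Thus \eqref{eq:block} gives $\int_0^1m_I\dd u\le C\log(2q)$. Divide by $|I|\ge2qL$.
\end{proof}

\subsection{The sum over all actions}

\begin{theorem}\label{thm:spike}
We have
\[
\lim_{L\to\infty}L^2F_h(e^{-L})
=\sum_{r\ge1}2r\,\varphi(2r)A_r^2=\frac{8\Cat^2}{21\,\zeta(3)}.
\]
\end{theorem}

\begin{proof}
Fix an integer $R\ge1$. Let $\mathcal M$ be the union of the arcs $|\theta-\theta_0|\le1/(\eta L)$, where $\theta_0$ runs over $(2\cdot R!)^{-1}\Z/\Z$. These arcs are disjoint for large $L$.

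Proposition~\ref{prop:uniform} gives $L\nu_\theta\le C$ everywhere. On each arc, substitute $\theta=\theta_0+s/L$ and apply Proposition~\ref{prop:local} with dominated convergence. There are $\varphi(2r)$ rationals with denominator $2r$, and $A_r<1/\eta$. Hence
\[
\lim_{L\to\infty}L^2\int_{\mathcal M}\nu_\theta\dd\theta
=\sum_{r\mid R!}\varphi(2r)\int_{-A_r}^{A_r}2r|s|\dd s
=\sum_{r\mid R!}2r\,\varphi(2r)A_r^2.
\]

By \eqref{eq:q}, every $\theta\notin\mathcal M$ has $q(\theta,L)>R$. The set of $\theta$ with a prescribed value $q$ has measure at most $2/(\eta L\sqrt q)$. Therefore
\[
L^2\int_{(\R/\Z)\setminus\mathcal M}\nu_\theta\dd\theta
\le C\sum_{q>R}\frac{\log(2q)}{q^{3/2}}.
\]
Letting $R\to\infty$ proves the first equality.

The sum equals $2\Cat^2\pi^{-2}\sum_r\varphi(2r)r^{-3}$. In the Euler product of $\sum_r\varphi(r)r^{-3}=\zeta(2)/\zeta(3)$, the factor at two is $7/6$. Replacing $\varphi(r)$ by $\varphi(2r)$ changes this factor to $4/3$ and preserves the others. Thus
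\[
c_*=\frac{2\Cat^2}{\pi^2}\cdot\frac87\cdot\frac{\zeta(2)}{\zeta(3)}
=\frac{8\Cat^2}{21\,\zeta(3)}.\qedhere
\]
\end{proof}

\section{Logarithmic barriers and irrational invariants}\label{sec:irrational}

The potential of $h$ oscillates by about $A_r/|\delta|$ at distance $|\delta|$ from a resonant flux. We now arrange oscillations of size about $2\kappa\log(1/|\theta|)$. They produce a power law whose exponent depends on $\kappa$.

Fix $\kappa\ge2$ and an integer $M\ge6\kappa$, and set
\[
w=2+a+a^{-1}+M^2(2-z-z^{-1}),\qquad
B_\kappa=wx^{-1}-w-\kappa(x^{-1}wx-w).
\]
Take $0<|\theta|\le1/2$ and put $d=2|\sin\pi\theta|\asymp|\theta|$. The fiber operator is
\begin{equation}\label{eq:B}
(B_\kappa\psi)_n=w_n(\psi_{n+1}-\rho_n\psi_n),
\end{equation}
where
\[
w_n=4\sin^2\pi(u+n\theta)+M^2d^2,\qquad
\rho_n=1+\kappa\Delta_n,\qquad \Delta_n=\frac{w_{n+1}}{w_n}-1.
\]
The quantity $2|\sin\pi(u+n\theta)|$ changes by at most $d$ at each step. Together with Bernoulli's inequality, this gives
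\begin{equation}\label{eq:rho}
|\Delta_n|\le\frac{3d}{\sqrt{w_n}}\le\frac1{2\kappa},\qquad
\frac12\le\rho_n\le\Bigl(\frac{w_{n+1}}{w_n}\Bigr)^{\kappa}.
\end{equation}
In this section, $m_I$ and $\nu_\theta$ refer to $B_\kappa$, and constants may depend on $\kappa$ and $M$.

\begin{theorem}\label{thm:power}
Let $\gamma=2\kappa+5/2$. Then $F_{B_\kappa}(\varepsilon)\asymp\varepsilon^{2/\gamma}$ as $\varepsilon\to0^+$.
\end{theorem}

\begin{proof}
We begin with the lower bound. Let $d$ be small and $|I|=\lceil3/|\theta|\rceil$. There are sites $j_-<j_+$ in $I$ such that the real numbers $u+j_\pm\theta$ lie within $|\theta|$ of two consecutive integers. Set
\[
\psi_j=\prod_{j_-\le k<j}\rho_k\quad(j_-\le j\le j_+),
\]
and $\psi_j=0$ elsewhere. By \eqref{eq:rho},
\[
\log\rho_k=\kappa\log\frac{w_{k+1}}{w_k}+O(\Delta_k^2),\qquad
\sum_{k=j_-}^{j_+}\Delta_k^2\le C\sum_{l\in\Z}\frac{d^2}{l^2d^2+d^2}\le C.
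\]
Hence $\psi_j\asymp(w_j/d^2)^\kappa$ on the support, and $\|\psi\|\ge cd^{-2\kappa-1/2}$. The vector $B_\kappa\psi$ is supported at $j_--1$ and $j_+$, where it is $O(d^2)$. Thus $\|B_\kappa\psi\|\le Cd^\gamma\|\psi\|$. Lemma~\ref{lem:count}(i) gives $\nu_\theta\ge cd$ whenever $d^\gamma\le c\varepsilon$. Integration in $\theta$ yields $F_{B_\kappa}(\varepsilon)\ge c\varepsilon^{2/\gamma}$.

For the upper bound, first solve \eqref{eq:B} forward from the left endpoint of an interval $I$ of length $n$. This gives $P_I=KB_\kappa+R$ with $R$ of rank one. The nonzero entries of $K$ have $i<j$ in $I$, and by \eqref{eq:rho} they satisfy
\[
K_{ji}=\frac1{w_i}\prod_{i<k<j}\rho_k
\le\frac1{w_i}\Bigl(\frac{w_j}{w_{i+1}}\Bigr)^\kappa\le Cw_i^{-\kappa-1}.
\]
Since $\int_0^1w_i^{-2\kappa-2}\dd u\le Cd^{-4\kappa-3}=Cd^{2-2\gamma}$, Lemma~\ref{lem:count}(ii) gives
\[
\nu_\theta\le\frac1n+C\varepsilon^2nd^{2-2\gamma}.
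\]
If $d\ge\varepsilon^{1/\gamma}$, then $d^{\gamma-1}/\varepsilon\ge1/2$, and the choice $n=\lceil d^{\gamma-1}/\varepsilon\rceil$ gives
\begin{equation}\label{eq:large-d}
\nu_\theta\le C\varepsilon d^{1-\gamma}.
\end{equation}

Next take $|I|=\lceil1/d\rceil$. The points $u+j\theta$, $j\in I$, traverse a real interval of bounded length, so $(w_j)_{j\in I}$ splits into boundedly many monotone runs. On a decreasing run we have $\rho_k\le1$, and we solve \eqref{eq:B} forward from its left endpoint. On an increasing run we have $\rho_k\ge1$, and we solve backward from its right endpoint. Now $R$ has bounded rank and every entry of $K$ has modulus at most $d^{-2}$. Hence
\begin{equation}\label{eq:small-d}
\nu_\theta\le Cd\,(1+\varepsilon^2d^{-6}).
\end{equation}

Use $\nu_\theta\le1$ for $d\le\varepsilon^{1/3}$, then \eqref{eq:small-d} up to $d=\varepsilon^{1/\gamma}$, and \eqref{eq:large-d} beyond it. The integral is $O(\varepsilon^{1/3}+\varepsilon^{2/\gamma})$. Since $\gamma>6$, the second term dominates.
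\end{proof}

\begin{corollary}\label{cor:irrational}
There is $B\in M_2(\Z H)$ with $\alpha(B)=4/(21+4\sqrt2)$.
\end{corollary}

\begin{proof}
Take $M=36$ and replace $\kappa$ in the definition of $B_\kappa$ by the matrix $\left(\begin{smallmatrix}5&1\\1&3\end{smallmatrix}\right)$. A constant orthogonal matrix conjugates the result to $B_{4+\sqrt2}\oplus B_{4-\sqrt2}$. Spectral density functions add under direct sums, and the first summand has the smaller exponent.
\end{proof}

\section{Polycyclic groups, Cayley graphs, and cogrowth}\label{sec:groups}

Every nonabelian torsion-free nilpotent group contains $H$. Indeed, take a noncentral element of the second center and an element that does not commute with it. Their commutator is central and has infinite order, so they generate a copy of $H$. By Gromov's theorem, a finitely generated group of polynomial growth has a torsion-free nilpotent subgroup of finite index. Such a group is therefore finitely presented, and it contains $H$ unless it is virtually abelian.

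\subsection{The Lott--L\"uck conjecture}

\begin{corollary}\label{cor:manifolds}
Let $\Gamma$ be a finitely presented group containing $H$. There are closed manifolds with fundamental group $\Gamma$ whose universal covers have fourth Novikov--Shubin invariant $0$ and $4/(21+4\sqrt2)$, respectively.
\end{corollary}

\begin{proof}
We use the standard realization of a matrix $T\in M_n(\Z\Gamma)$, with $T=h$ or $T=B$. Wedge $n$ three-spheres onto a finite presentation complex, and attach $n$ four-cells so that the fourth boundary operator of the universal cover is $T$. Embed a homotopy equivalent four-dimensional simplicial complex in $\R^{10}$. The boundary of a smooth regular neighborhood maps to this complex by a five-connected map. Such a map preserves the fundamental group and the fourth Novikov--Shubin invariant \cite[Theorem~2.55]{LuckBook}.
\end{proof}

For polycyclic groups without a Heisenberg subgroup, we follow the argument of \cite{KV} for $\mathrm{Sol}$. It needs the following theorem of Le Borgne \cite{LeBorgne}: for an ergodic automorphism of a torus, the Birkhoff sums of a smooth function with mean zero and positive asymptotic variance satisfy Donsker's invariance principle.

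\begin{theorem}\label{thm:polycyclic}
Let $\Gamma$ be virtually polycyclic. Every matrix over $\Z\Gamma$ has positive Novikov--Shubin invariant if and only if $\Gamma$ is virtually abelian.
\end{theorem}

\begin{proof}
Positivity over $\Z^m$ is proved in \cite{Lott,LuckZd}. Restriction to a subgroup of finite index multiplies $F_T$ by the index, so positivity holds for virtually abelian groups.

Suppose that $\Gamma$ is not virtually abelian. By Theorem~\ref{thm:spike}, we may assume that it does not contain $H$. Passing to a subgroup of finite index, we may also assume that it is torsion-free and polycyclic. Its Fitting subgroup is nilpotent, hence isomorphic to some $\Z^m$, and contains its own centralizer. The quotient is an infinite polycyclic subgroup of $\mathrm{GL}_m(\Z)$. Thus some $t\in\Gamma$ acts on $\Z^m$ with infinite order.

If all eigenvalues of $t$ were roots of unity, a power of $t$ would be a nontrivial unipotent matrix, and $\Gamma$ would contain $H$. Hence the characteristic polynomial of $t$ has a noncyclotomic irreducible factor $P$. Set $\Lambda=\ker P(t)\subset\Z^m$. The dual automorphism $U$ of $\widehat\Lambda$, given by $(U\xi)(v)=\xi(t^{-1}vt)$, has no root of unity as an eigenvalue. In particular, $U^2$ is ergodic.

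Choose $v\in\Lambda\setminus\{1\}$ and set $T=t(2+v)+(2+v^{-1})t^{-1}$. Up to a diagonal unitary, its fibers are Jacobi matrices with $b_k=|2+(U^k\xi)(v)|\in[1,3]$. Their kernels have dimension at most two, so \eqref{eq:trace} with $|I|\to\infty$ gives $F_T(0)=0$.

Let $f(\xi)=\log|1+\xi(v)/2|$. Then $V_{2n}$ is the $n$th Birkhoff sum of $f-f\circ U$ under $U^2$. The Fourier series of $f$ involves only nontrivial powers of $v$. No nonzero power of $t$ has a rational eigenvalue on $\Lambda$, since such an eigenvalue would be $\pm1$. The functions $f\circ U^k$ are therefore pairwise orthogonal, and the asymptotic variance is $2\|f\|_2^2>0$.

Take $n=\lceil L^2\rceil$. By the invariance principle, the event
\[
V_{2n}-V_0\ge2L,\qquad V_{2n}-V_{4n}\ge2L
\]
has probability at least $c$ for large $L$. On this event, Lemma~\ref{lem:jacobi}(i) with $(k_-,j,k_+)=(-1,2n,4n+1)$ and Lemma~\ref{lem:count}(i) give $m_{\{0,\dots,4n\}}\ge1/2$. Hence $F_T(\varepsilon)\ge c/L^2$ and $\alpha(T)=0$.
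\end{proof}

\subsection{Cayley graphs}

We now realize the singularity by a generating set without multiplicities. Call a finite family $(c_i)$ in a group $\Gamma\supset H$ \emph{separated} if the elements
\[
c_i^{-1}bc_j,\qquad b\in\{x^{\pm1},y^{\pm1}\},
\]
are distinct for distinct triples $(i,b,j)$.

\begin{lemma}\label{lem:separated}
Given a nonempty separated family $(c_i)$ and $s\in\Gamma$, there is $v\in H$ such that the family remains separated after $c=vs$ is added.
\end{lemma}

\begin{proof}
Identify the real Heisenberg group with $\R^3$ by exponential coordinates. Left and right translations are affine, and $H$ contains a lattice of $\R^3$. It suffices to show that each possible coincidence confines $v$ to an affine plane.

The new elements have the three forms $c^{-1}bc_j$, $c_i^{-1}bc$, and $c^{-1}bc$. After cancelling $c$, separation of the old family shows that two of the same form are distinct. An equality between an element of one of the first two forms and an old element, or an element of the third form, determines $v$. An equality between $c^{-1}bc$ and an old element confines $v$ to a coset of the centralizer of $b$ in $H$, which lies in a plane.

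The remaining equality $c^{-1}bc_j=c_i^{-1}b'c$ has the form $vg_1v=g_2$ with $g_1,g_2\in\Gamma$ fixed. If $v_0$ is one solution in $H$, then every other is $v_0k$, where $k\in H$ is inverted under conjugation by $t=g_1v_0$. If these elements $k$ commute pairwise, they lie in a plane. Otherwise two of them generate a subgroup $H'$ of finite index in $H$, normalized by $t$. Conjugation by $t$ on $H'$ extends to an automorphism of the real Heisenberg group. This automorphism acts by $-1$ on the abelianization, hence trivially on the center. Each $k$ has a nonzero power in $H'$, so it lies in the $(-1)$-eigenspace, which is a plane.
\end{proof}

We also use the following example of Campbell--Ferguson--Forcade \cite{CFF}: the polynomial
\[
P_0(\lambda)=1+\lambda+\lambda^2+\lambda^3+\lambda^4+\lambda^7+\lambda^8+\lambda^{10}+\lambda^{12}
\]
satisfies $\min_{|\lambda|=1}|P_0(\lambda)|>1$. The products $\prod_{i=0}^nP_0(\lambda^{13^i})$ have coefficients in $\{0,1\}$, constant term one, and arbitrarily large minimum modulus on the unit circle.

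\begin{theorem}\label{thm:cayley}
Every finitely generated group $\Gamma$ containing $H$ has a finite symmetric generating set $S$ such that $h_S=\sum_{s\in S}s$ satisfies $F_{h_S}(\varepsilon)\sim c_*/\log^2\varepsilon$.
\end{theorem}

\begin{proof}
Let $s_1,\dots,s_m$ generate $\Gamma$, and choose one of the products $P$ above with minimum modulus greater than $m$. The identities
\[
a^{-k}xa^l=xa^{l-k}z^{-k},\qquad a^{-k}ya^l=xa^{l-k+1}z^{-k}
\]
and their inverses show that any finite family of distinct even powers of $a$ is separated. Start with the support of $P(a^2)$ and add elements $v_1s_1,\dots,v_ms_m$ by Lemma~\ref{lem:separated}. The sum of the resulting family,
\[
Y=P(a^2)+v_1s_1+\dots+v_ms_m,
\]
is invertible on $\ell^2(\Gamma)$, because $\|P(a^2)^{-1}\|<1/m$.

By separation, $Y^*hY=h_S$ for a finite symmetric set $S$. This set contains $x$, $y$, and every $xv_is_i$, so it generates $\Gamma$. The min--max description of spectral density functions \cite[Section~2.1]{LuckBook} gives
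\[
F_h\bigl(\|Y\|^{-2}\varepsilon\bigr)\le F_{h_S}(\varepsilon)
\le F_h\bigl(\|Y^{-1}\|^2\varepsilon\bigr).
\]
Both bounds are asymptotic to $c_*/\log^2\varepsilon$.
\end{proof}

\subsection{Cogrowth series}

Let $S$ be a finite symmetric generating set of $\Gamma$, and let $\mu$ be the spectral measure of $h_S$. The cogrowth series is
\[
\mathcal C_S(t)=\sum_{n\ge0}\tr_\Gamma(h_S^n)\,t^n=\int\frac{\dd\mu(\lambda)}{1-t\lambda}.
\]

\begin{lemma}\label{lem:dfinite}
If $\mathcal C_S$ is D-finite and $\mu(\{0\})=0$, then $F_{h_S}(\varepsilon)=O(\varepsilon^c)$ for some $c>0$.
\end{lemma}

\begin{proof}
The integral continues $\mathcal C_S$ along the imaginary axis. Its even part is also D-finite, and at $t=ie^L$ it equals
\[
p(L)=\int\frac{\dd\mu(\lambda)}{1+\lambda^2e^{2L}}\ge\frac12F_{h_S}(e^{-L}).
\]
Thus $\sum_ja_j(e^{-L})p^{(j)}(L)=0$ for finitely many polynomials $a_j$. After dividing by a power of $e^{-L}$, we may assume that they do not all vanish at zero.

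Each derivative of $p$ is bounded, because the same is true of $v\mapsto(1+e^{2v})^{-1}$. Hence $\sum_ja_j(0)p^{(j)}(L)=O(e^{-L})$. By variation of constants, $p$ is an exponential polynomial plus $O(e^{-L/2})$. Moreover, $p(L)\to\mu(\{0\})=0$. An exponential polynomial that tends to zero does so exponentially, and the claim follows.
\end{proof}

\begin{theorem}\label{thm:cogrowth}
For the generating set of Theorem~\ref{thm:cayley}, the series $\mathcal C_S$ is not D-finite. A finitely generated amenable group has D-finite cogrowth series for every finite symmetric generating set if and only if it is virtually abelian.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:dfinite}. It covers every finitely generated virtually nilpotent group that is not virtually abelian. For an amenable group that is not virtually nilpotent, no finite symmetric generating set has a D-finite cogrowth series \cite{BM}. For a virtually abelian group, every cogrowth series is the diagonal of a rational series \cite[Theorem~B]{Bishop}, and hence is D-finite.
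\end{proof}

\section{Conclusions and further questions}

The spectral measure of the Heisenberg group near zero is determined by the actions $A_r=\Cat/(\pi r^2)$ of the complex trajectories joining Dirac points. Every rational flux with even denominator contributes at the leading order $\log^{-2}\varepsilon$. Barriers of logarithmic height give irrational exponents instead. Thus both parts of the Lott--L\"uck conjecture fail for every group of polynomial growth that is not virtually abelian.

Our arguments leave the following questions open.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item Does every matrix $T$ over $\Z H$ satisfy $F_T(\varepsilon)-F_T(0)=O(\log^{-2}\varepsilon)$? What is the optimal bound for nilpotent groups of higher step?
\item Theorem~\ref{thm:cogrowth} uses a specially chosen generating set. Can a nilpotent group of step at least three, without torsion, have a D-finite cogrowth series for some other one?
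\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BVZ} C.~B\'eguin, A.~Valette, and A.~\.Zuk, \emph{On the spectrum of a random walk on the discrete Heisenberg group and the norm of Harper's operator}, J. Geom. Phys. \textbf{21} (1997), 337--356.

\bibitem{BM} J.~Bell and M.~Mishna, \emph{On the complexity of the cogrowth sequence}, J. Comb. Algebra \textbf{4} (2020), 73--85.

\bibitem{Bishop} A.~Bishop, \emph{On groups whose cogrowth series is the diagonal of a rational series}, arXiv:2301.07589.

\bibitem{Bodart} C.~Bodart, \emph{A virtually nilpotent group whose Green series is not D-finite}, arXiv:2409.13395.

\bibitem{CFF} D.~M. Campbell, H.~R.~P. Ferguson, and R.~W. Forcade, \emph{Newman polynomials on $|z|=1$}, Indiana Univ. Math. J. \textbf{32} (1983), 517--525.

\bibitem{Dyson} F.~J. Dyson, \emph{The dynamics of a disordered linear chain}, Phys. Rev. \textbf{92} (1953), 1331--1338.

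\bibitem{GP} S.~Garrabrant and I.~Pak, \emph{Words in linear groups, random walks, automata and P-recursiveness}, J. Comb. Algebra \textbf{1} (2017), 127--144.

\bibitem{Grabowski} \L.~Grabowski, \emph{Group ring elements with large spectral density}, Math. Ann. \textbf{363} (2015), 637--656.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, \emph{Analyse semi-classique pour l'\'equation de Harper II: comportement semi-classique pr\`es d'un rationnel}, M\'em. Soc. Math. France \textbf{40} (1990).

\bibitem{JK} S.~Jitomirskaya and I.~Krasovsky, \emph{Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum}, arXiv:1909.04429.

\bibitem{KS} K.~Kokhas and A.~Suvorov, \emph{Spectral estimations for Laplace operator for the discrete Heisenberg group}, arXiv:math/9905133.

\bibitem{KV} M.~Kotowski and B.~Vir\'ag, \emph{Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups}, Comm. Math. Phys. \textbf{352} (2017), 905--933.

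\bibitem{LeBorgne} S.~Le Borgne, \emph{Limit theorems for non-hyperbolic automorphisms of the torus}, Israel J. Math. \textbf{109} (1999), 61--73.

\bibitem{Lott} J.~Lott, \emph{Heat kernels on covering spaces and topological invariants}, J. Differential Geom. \textbf{35} (1992), 471--510.

\bibitem{LL} J.~Lott and W.~L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.

\bibitem{LuckBook} W.~L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{LuckZd} W.~L\"uck, \emph{Estimates for spectral density functions of matrices over $\C[\Z^d]$}, Ann. Math. Blaise Pascal \textbf{22} (2015), 73--88.

\bibitem{PS} I.~Pak and D.~Soukup, \emph{Algebraic and arithmetic properties of the cogrowth sequence of nilpotent groups}, arXiv:2210.09419.

\bibitem{Sauer} R.~Sauer, \emph{Power series over the group ring of a free group and applications to Novikov--Shubin invariants}, in: High-Dimensional Manifold Topology, World Scientific, 2003, 449--468.

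\bibitem{Tang} X.~Tang, \emph{Resurgence and complex geodesics for the Heisenberg heat kernel}, arXiv:2609.23608.

\end{thebibliography}

\end{document}
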